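\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\NN{\mathbb N}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\CC{\mathbb C}
\def\Sel{\mathcal S}\def\K{\mathcal K}\def\W{\mathcal W}\def\A{\mathcal A}
\def\epsilon{\varepsilon}\def\les{\lessapprox}\def\ges{\gtrapprox}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{corollary}{Corollary}

\begin{document}

\title[The conductor in degree 2]{Euler products, continued fractions and the conductor of $L$-functions of degree 2}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} Let $F$ be a function of degree 2 in the Selberg class, with a polynomial Euler product and with $\sum_p|a(p)|^2/p=\infty$. We prove that its conductor is not an algebraic irrational number. Nothing is assumed about the twists of $F$, its gamma factors, its pole or the size of its conductor. If the sum diverges also over the primes with $\chi(p)\ne1$, for each non-principal character $\chi$, then the conductor is an integer or is transcendental. The proof combines correlation estimates for multiplicative functions, an intersection theorem for Cantor sets and a spectral gap in ${\rm PSL}_2(\RR)$.

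\section{Introduction}

This paper is about the conductor conjecture for the Selberg class $\Sel$. A function $F$ of the extended class $\Sel^\sharp$ is a non-zero Dirichlet series $\sum a(n)n^{-s}$, absolutely convergent for $\sigma>1$, such that $(s-1)^mF(s)$ is entire of finite order for some $m$ and
\[
\Phi(s)=Q^s\prod_{j}\Gamma(\lambda_js+\mu_j)F(s)\quad\text{satisfies}\quad \Phi(s)=\omega\overline{\Phi(1-\bar s)}.
\]
Here $Q,\lambda_j>0$, $\Re\mu_j\ge0$ and $|\omega|=1$. The members of $\Sel$ have in addition an Euler product and obey the Ramanujan bound. Degree and conductor are
\[
d_F=2\sum_j\lambda_j,\qquad q_F=(2\pi)^{d_F}Q^2\prod_j\lambda_j^{2\lambda_j},
\]
and a subscript on $\Sel$ or $\Sel^\sharp$ indicates the degree. By definition $q_F$ is only a positive real number. The conjecture says that it is an integer when $F\in\Sel$.

Below degree 2 this follows from the work of Kaczorowski and Perelli \cite{KP1,KP7}. They began the study of degree 2 in \cite{KP}, and classified the functions of conductor 1 in \cite{KPc}. With Radziejewski \cite{KPR} they found many numbers which are not conductors in $\Sel_2^\sharp$. Such numbers cannot exceed 4, since by Hecke \cite{Hec} every real $q>4$ is the conductor of infinitely many independent functions in $\Sel_2^\sharp$. Beyond 4 the group generated by periodicity and the functional equation has infinite covolume, and any restriction must come from the Euler product. The Euler product is used in this range by Conrey and Farmer \cite{CF} and by Booker, Lee and Zubrilina \cite{BLZ}, but there the conductor is an integer by hypothesis. Our main result, Theorem 3, excludes all algebraic irrational conductors.

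We call $F\in\Sel_2^\sharp$ \emph{regular} if $a(n)$ is multiplicative, $|a(n)|\le d_\partial(n)$ for some divisor function $d_\partial$, and
\begin{equation}\label{div}
\sum_p\frac{|a(p)|^2}{p}=\infty .
\end{equation}
The first two conditions hold whenever $F\in\Sel_2$ has a polynomial Euler product, that is $F_p(s)=\prod_{j\le\partial}(1-\alpha_j(p)p^{-s})^{-1}$, since then $|\alpha_j(p)|\le1$; see \cite[Section 2]{KP}. The third is a weak form of Selberg's conjecture $\sum_{p\le x}|a(p)|^2/p=n_F\log\log x+O(1)$, $n_F\in\NN$.

Replacing $F(s)$ by $F(s-i\theta)$ changes neither $q_F$ nor $|a(n)|$. We therefore assume throughout that $\sum_j\Im\mu_j=0$, and allow the pole to lie anywhere on $\sigma=1$. Let $\rho$ be the multiplicative function with
\[
\rho(p^k)=p^{-k/2}\sum_{i\ge0}\frac{a(p^{i+k})\overline{a(p^i)}}{p^{i}}\Big/\sum_{i\ge0}\frac{|a(p^i)|^2}{p^{i}} .
\]
The first theorem contains everything we need to know about $F$.

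\begin{theorem}
Let $F$ be regular, of conductor $q$. There are continuous functions $U_j$ of period $1$, with $\int_0^1|U_j|^2=1$ and $U_j\to0$ weakly, such that

i) for every $k\in\NN$, $U_j\big(\frac{x}{qkx+1}\big)-U_j(x)\to0$ in $L^2_{\rm loc}(0,\infty)$;

ii) for coprime $m,m'\in\NN$ and $l\in\ZZ$, the measures $U_j\big(\frac{mx+l}{m'}\big)\overline{U_j(x)}\,dx$ converge weakly on $\RR$ to $\overline{\rho(m)}\rho(m')\,dx$.
\end{theorem}

We identify an element of $G={\rm SL}_2(\RR)$ with its M\"obius map. Let $\W$ be the semigroup generated by the \emph{letters}
\[
A_{k,l}=\begin{pmatrix}1&0\\ qk&1\end{pmatrix}\begin{pmatrix}1&l\\0&1\end{pmatrix},\qquad k,l\in\NN .
\]
By \emph{i)}, the correlation that \emph{ii)} gives for an affine map $b$ is shared, with no loss, by all of $\W^{-1}b\W$. The second theorem shows that this set is very far from discrete.

\begin{theorem}
Let $q>0$ be algebraic and irrational. There are $c_0,C_0>0$ and a compact set $\K\subset G$ with the following property. Given integers $m,m'\ge C_0$ with $1/2\le m/m'\le2$, there is a map $b(x)=(mx+l)/m'$, $l\in\ZZ$, such that for arbitrarily large $n$ some set $S\subset\K$ with $|S|\ge e^{c_0n}$ satisfies:

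i) each $h\in S$ is $u^{-1}bv$, where $u,v$ are products of at most $C_0n$ letters with indices at most $C_0$;

ii) each $h\in S$ maps some point of $[-1/2,1/2]$ into $[-1/2,1/2]$;

iii) $h_1^{-1}h_2h_3^{-1}\cdots h_{2\nu}\ne\pm1$ whenever $\nu\geq1$, $h_i\in S$ and $h_i\ne h_{i+1}$ for $i<2\nu$.
\end{theorem}

The spectral gap theorem of Boutonnet, Ioana and Salehi Golsefidy \cite{BIS} forbids a weakly null sequence to correlate with all its translates by such a set. This gives

\begin{theorem}
The conductor of a regular function is not an algebraic irrational number.
\end{theorem}

In particular, if $\lambda^2$ is algebraic and irrational, no form on the Hecke group $G(\lambda)$ has a regular $L$-function. For rational conductors a short argument based on Theorem 1 yields a complement.

\begin{theorem}
Let $F$ be regular with $q_F\in\QQ$, and suppose that
\begin{equation}\label{nolac}
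\sum_{\chi(p)\ne1}\frac{|a(p)|^2}{p}=\infty\quad\text{for every non-principal Dirichlet character }\chi .
\end{equation}
Then $q_F\in\NN$.
\end{theorem}

\begin{corollary}
If $F\in\Sel_2$ has a polynomial Euler product and satisfies \eqref{nolac}, then $q_F$ is an integer or is transcendental.
\end{corollary}

{\bf Remarks.} {\bf 1.} We do not prove the full conductor conjecture in degree 2. Transcendental conductors are not excluded, because we rely on Liouville's inequality; without algebraic entries the required spectral gap is an open problem. Nor can we remove \eqref{div} or the divisor bound.

{\bf 2.} The sieve argument in Theorem 1 follows Holowinsky \cite{Hol}. Playing dilations by primes against a Fuchsian group goes back, for lattices, to Bourgain, Sarnak and Ziegler \cite{BSZ}. Section 4 uses the method of Bourgain and Gamburd \cite{BG}, carried to ${\rm SL}_2(\RR)$ by Bourgain and Yehudayoff \cite{BY}.

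{\bf 3.} Theorem 2 rests on the fact that, however large $q$ is, the letters generate Cantor sets of dimension above $1/2$. We need two such sets to intersect in a prescribed rational position. Results for generic sets, as in Moreira and Yoccoz \cite{MY}, or for almost all positions, as in Algom, Rodriguez Hertz and Wang \cite{ARW}, do not give this. Lemma 3.6 is a slicing bound of the kind proved by Shmerkin \cite{Shm} and Wu \cite{Wu} for self-similar sets. The two-scale use of projection theorems in Lemma 3.5 adapts the multislicing idea of B\'enard and He \cite{BH}.

\section{Proof of Theorem 1}

Put $e(z)=e^{2\pi iz}$ and
\[
E(x)=\exp\Big(\sum_{p\le x}\frac{|a(p)|^2}p\Big),\qquad V(x)=\sum_{p\le x}\frac{(1-|a(p)|)^2}p .
\]
Then $E(x)\to\infty$. The standard estimates for non-negative divisor-bounded multiplicative functions give
\begin{equation}\label{mean}
\sum_{n\le x}|a(n)|^2\ll\frac{xE(x)}{\log x},\qquad \sum_{n\le x}\frac{|a(n)|^2}n\asymp E(x)\asymp E(x^2).
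\end{equation}
Define
\[
f(z)=\sum_{n\ge1}\frac{a(n)}{\sqrt n}e(nz),\qquad U_X(x)=\frac{f(x+i/X)}{N_X},\qquad N_X^2=\int_0^1|f(x+i/X)|^2dx .
\]
By \eqref{mean}, $N_X^2\sim\sum_{n\le X}|a(n)|^2/n\to\infty$. Each Fourier coefficient of $U_X$ thus tends to $0$, so $U_X\to0$ weakly.

\begin{lemma}
For some $\omega_1$ of modulus $1$, $U_X(x)-\omega_1\overline{U_X(1/(qx))}\to0$ in $L^2_{\rm loc}(0,\infty)$.
\end{lemma}

\begin{proof}
Let $x$ range over a compact subset of $(0,\infty)$ and let $0<\phi\le1$. In the formula
\[
f(z)=\frac1{2\pi i}\int_{(1)}\Gamma(s)(-2\pi iz)^{-s}F(s+\tfrac12)\,ds
\]
move the part $|t|\ge t_0$ of the contour to $\sigma=0$, with $t_0$ large and fixed. We obtain
\[
f(xe^{i\phi})=\frac1{2\pi}\int_{-\infty}^{-t_0}Z(t)e^{t\phi}(\sqrt q\,x)^{-it}dt+O(1),
\]
where $Z(t)=\Gamma(it)e^{-\pi t/2}(\sqrt q/2\pi)^{it}F(\frac12+it)$. By Stirling's formula, as $t\to-\infty$ the factors multiplying $F(\frac12+it)$ in $Z(t)$ and in $\Phi(\frac12+it)$ both have argument
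\[
t\log\frac{\sqrt q\,|t|}{2\pi e}+\text{constant}+O(1/|t|).
\]
The functional equation and the convexity bound $F(\frac12+it)\ll|t|^{1/2+\epsilon}$ give $Z(t)-\omega_1\overline{Z(t)}\ll|t|^{-1+\epsilon}$. By Plancherel's theorem,
\begin{equation}\label{ray}
f(xe^{i\phi})-\omega_1\overline{f(e^{i\phi}/(qx))}
\end{equation}
is bounded in $L^2_{\rm loc}(0,\infty)$, uniformly in $\phi$.

For fixed $C\geq1$ let $M(x)$ be the supremum of $|f(z)-f(x+i/X)|$ over $|\Re z-x|\le C/X$, $1/(CX)\le\Im z\le C/X$. The mean value inequality for $|f'|^2$, Parseval's identity and \eqref{mean} give
\[
\int_0^1M(x)^2dx\ll X^{-2}\sum_n n|a(n)|^2e^{-n/(CX)}\ll\frac{E(X)}{\log X}.
\]
So, with $\phi=1/X$, both points in \eqref{ray} may be moved to the line $\Im z=1/X$ at a cost $o(N_X)$ in norm.
\end{proof}

Choose a sequence of $X$ along which, for all coprime $m,m'$, the measures $U_X(mx)\overline{U_X(m'x)}\,dx$ on $\RR/\ZZ$ converge weakly. Call the limits $\nu_{m,m'}$.

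\begin{lemma}
We have $\nu_{m,m'}=\overline{\rho(m)}\rho(m')\,dx$.
\end{lemma}

\begin{proof}
Extend $a$ by zero off $\NN$. By \eqref{mean} and the Cauchy--Schwarz inequality,
\begin{equation}\label{ch}
c(h):=\int e(hx)\,d\nu_{m,m'}=\lim\frac{\sqrt{mm'}}{N_X^2}\sum_{n\le X}\frac{a(n/m)\overline{a((n+h)/m')}}n .
\end{equation}
For $h=0$, separate the part of $n$ composed of primes dividing $mm'$, and do the same in the sum approximating $N_X^2$. The sum of $|a(n)|^2/n$ over $n\le X$ coprime to $mm'$ is slowly varying by \eqref{mean}. Dominated convergence gives $c(0)=\overline{\rho(m)}\rho(m')$. It remains to show that $c(h)=0$ for $h\ne0$.

\emph{Case 1: $V(x)\to\infty$.} Let $g$ be multiplicative, equal to $d_\partial$ on powers of primes dividing $mm'$ and to $|a|$ on other prime powers. The sieve bound of Nair and Tenenbaum \cite{NT} (see also \cite{Hen}) states that, for fixed $h\ge1$,
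\[
\sum_{n\le x}g(n)g(n+h)\ll x\exp\Big(2\sum_{p\le x}\frac{g(p)-1}p\Big).
\]
The right side is $\ll xE(x)e^{-V(x)}/\log x$. Write $E_j,V_j$ for the values at $2^{2^j}$, and let $J$ be least with $2^{2^J}\ge X$. By partial summation the sum in \eqref{ch} is $\ll1+\sum_{j\le J}E_je^{-V_j}$.

Since $t^2+(1-t)^2\ge1/2$, Mertens' theorem shows that every large $j$ satisfies $E_j\ge e^{1/8}E_{j-1}$ or $V_j\ge V_{j-1}+1/8$. Over the $j$ of the first kind we have $\sum E_j\ll E_J$, and $e^{-V_j}\to0$. Over those of the second kind $\sum e^{-V_j}$ converges, and $E_j/E_J\to0$ for fixed $j$. Both kinds contribute $o(E_J)$, so $c(h)=0$.

\emph{Case 2: $V(x)$ is bounded.} We use the following case of a theorem of Tao and Ter\"av\"ainen \cite[Theorem 1.1]{TT}. Let $g_0,g_1$ be multiplicative and bounded by $1$, with $g_0(p)g_1(p)=1$ for large $p$. If $(\log X)^{-1}\sum_{n\le X}g_0(n)g_1(n+h)/n$ converges along a sequence of $X$ for every $h\ge1$, then the limit is a uniform limit on $h\ge1$ of periodic functions $P$, each satisfying $P(hh')=P(h)$ for $h'$ coprime to its period.

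For large $z$ define a multiplicative function $a_z$ as follows. If $p\le z$, let $a_z(p^i)$ be $a(p^i)$ for $i\le z$ and $0$ for $i>z$. If $p>z$, let $|a_z(p^i)|=1$ and $a(p^i)=|a(p^i)|a_z(p^i)$. Put $\sigma=1+1/\log X$ and $Y=\exp\sum_{p>z}(|a(p)|-1)p^{-\sigma}$. Since $V$ is bounded, the Euler products show that the ratios of
\[
\sum|a(n)|^2n^{-\sigma},\qquad Y\sum a(n)\overline{a_z(n)}n^{-\sigma},\qquad Y^2\sum|a_z(n)|^2n^{-\sigma}
\]
tend to $1$ as $z\to\infty$, uniformly in $X$. Hence $Y^2\log X\asymp_zN_X^2$ and
\[
\sum_{n\le X}\frac{|a(n)-Ya_z(n)|^2}n\le\epsilon(z)N_X^2,\qquad\epsilon(z)\to0 .
\]
Both $a_z(n/m)$ and $a_z(n/m')$ are finite linear combinations of multiplicative functions bounded by $1$ and agreeing with $a_z$ at large primes. Passing to subsequences, we conclude that $c(h)$ is a uniform limit of functions $P$ as above on $h\ge1$, and likewise on $h\le-1$.

The mass of an atom at $x$ is the mean value of $c(h)e(-hx)$ over positive $h$, and also over negative $h$. So all atoms of $\nu_{m,m'}$ are rational, and their masses depend only on the denominator. Moreover, if there are no atoms then $c(h)=0$ for $h\ne0$, by the uniqueness theorem for almost periodic sequences. By the Cauchy--Schwarz inequality it suffices to show that $\nu=\nu_{1,1}$ has no atoms.

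Lemma 2.1 gives $\nu\{x\}=qx^2\nu\{1/(qx)\}$ for $x>0$. Suppose there is an atom with denominator $d$. For every large prime $p$ the point $d/(qp)$ then has mass $\gg p^{-2}$. This is impossible if $q$ is irrational. If $q$ is rational, the denominators of these points are distinct and divisible by $p$, so the total mass is $\gg\sum_p1/p$, again impossible.
\end{proof}

Let $U_j$ be the chosen sequence. With $\iota(x)=1/(qx)$ we have $x/(qkx+1)=\iota(k+\iota(x))$, so \emph{i)} follows from two applications of Lemma 2.1. For \emph{ii)}, write $l=mi-m'i'$ with $i,i'\in\ZZ$, substitute $x=m'y-i$ and apply Lemma 2.2. \qed

\section{Proof of Theorem 2}

{\bf 1. Definitions and notation.} Fix an embedding $z\mapsto z^*$ of $\QQ(q)$ in $\CC$ with $q^*\ne q$. Let $A=A_{1,1}$. Then $A(0)=1/(1+q)$ differs from $A^*(0)$. Choose $0<r<1/4$ so small that the disc $D=\{|z|\le r\}$ satisfies
\begin{equation}\label{disj}
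b(D)\cap A^*(D)=\emptyset\quad\text{if}\quad b(x)=\lambda x+\beta,\ \ \tfrac12\le\lambda\le2,\ \ |\beta-A(0)|\le4r .
\end{equation}
Let $\K_0\subset G$ be the compact set of all $A^{-1}b$ with such real $b$.

Write $T^k(z)=z+k$, so that $A_{k,l}=\iota T^k\iota T^l$. For $i=1,2$ we use the alphabet
\[
\A_i=\{A_{k,l}:\ k,l\in\{M_i,2M_i,\dots,L_iM_i\}\},
\]
where $M_1,L_1,M_2,L_2$ are large integers chosen in this order. For $|k|\ge M_1$, the map $\iota T^k$ sends $D\cup\iota(D^c)$ into the interior of $D$ and contracts $D$. The same holds with $\iota^*$ for $\iota$. Distinct letters map $D$ onto disjoint discs, and so do their conjugates.

Let $K_i\subset[0,r]$ be the attractor of $\A_i$ and $\Delta_i<1$ its dimension. As the harmonic series diverges, $\sum_{B\in\A_i}\inf_{[0,r]}|B'|^{1/2}>1$ for large $L_i$. Hence $\Delta_i>1/2$ and
\[
\kappa_0:=\Delta_1+\Delta_2-1>0 .
\]
From now on $u,u'$ are words in $\A_1$ and $v,v'$ are words in $\A_2$. A word in either alphabet factors as
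\[
u=\begin{pmatrix}1&x_u\\0&1\end{pmatrix}\begin{pmatrix}1/d_u&0\\0&d_u\end{pmatrix}\begin{pmatrix}1&0\\y_u&1\end{pmatrix},\qquad x_u=u(0)\in[0,r].
\]
The anti-automorphism $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)^\dagger=\left(\begin{smallmatrix}a&c/q\\qb&d\end{smallmatrix}\right)$ sends $A_{k,l}$ to $A_{l,k}$. It preserves both alphabets and $d_u$, and $y_u=qx_{u^\dagger}$ is bounded.

The \emph{length} $\ell(u)=2\log d_u$ satisfies $\ell(uu')=\ell(u)+\ell(u')+O(1)$ and is comparable to the number of letters. On $[0,r]$ the derivative of $u$ is $\asymp e^{-\ell(u)}$. Let $W_i(n)$ be the set of words in $\A_i$ of length at least $n$ whose proper prefixes have length less than $n$. The sets $uK_i$, $u\in W_i(n)$, partition $K_i$, and the corresponding points $x_u$ are $\gg e^{-n}$ apart. The normalized Hausdorff measure $m_i$ on $K_i$ satisfies $m_i(uB)\asymp e^{-\Delta_i\ell(u)}m_i(B)$, and $m_i(J)\ll|J|^{\Delta_i}$ for intervals $J$.

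For a real matrix $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ put
\[
[g;x,y]=ay+b-x(cy+d)=\det\Big(g\binom y1,\binom x1\Big).
\]
If $Z=T^{-x_u}gT^{x_v}$, then $Z_{12}=[g;x_u,x_v]$ and
\begin{equation}\label{norm}
\|u^{-1}gv\|\asymp\left\|\begin{pmatrix}Z_{11}d_u/d_v&Z_{12}d_ud_v\\ Z_{21}/(d_ud_v)&Z_{22}d_v/d_u\end{pmatrix}\right\| .
\end{equation}
We measure the intersection of $K_1$ and $gK_2$ by
\[
I_n(g)=e^n\,(m_1\times m_2)\{(x,y):\ |[g;x,y]|\le e^{-n}\}.
\]
For $(u,v)\in W_1(n)\times W_2(n)$ and $x,y\in[0,r]$ we have $|[g;ux,vy]|\asymp e^{-n}|[u^{-1}gv;x,y]|$. Summing over these pairs, we find a constant $C$ with
\begin{equation}\label{rec}
C^{-1}\sum_{u,v}I_{m+C}(u^{-1}gv)\le e^{\kappa_0n}I_{n+m}(g)\le C\sum_{u,v}I_{m-C}(u^{-1}gv).
\end{equation}
By \eqref{norm}, if $g$ stays in a compact set, so do the matrices $u^{-1}gv$ with $I_0(u^{-1}gv)\ne0$. Let $\K$ be such a compact set for $g\in\K_0$.

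Fix $\lambda$. For $x,y\in[0,r]$ and large $n$, the $\beta$ with $|[A^{-1}b;x,y]|\le e^{-n}$ form an interval of length $\asymp e^{-n}$ about $A(x)-\lambda y$. It lies in the range in \eqref{disj}. Averaging over $\beta$, we find $c_1>0$ such that, for all large $n$ and all $m'\ge e^{2n}$,
\begin{equation}\label{start}
I_n(A^{-1}b)\ge c_1\quad\text{for some }\beta\in\tfrac1{m'}\ZZ\text{ with }|\beta-A(0)|\le4r .
\end{equation}
Our task is to continue this lower bound, up to a power of $n$, when $n$ grows and $b$ stays fixed.

In the next definitions all objects depend on $n$, which tends to infinity along a sequence, and the terms $o(n)$ are uniform over the sets considered. We write $X\les Y$ for $X\le e^{o(n)}Y$, and $X\approx Y$ if also $Y\les X$. An element $h\in G$ is \emph{moderate} if $\|h\|\les1$. A pair $(u,v)$ has \emph{length} $tn$ if $\ell(u),\ell(v)=tn+o(n)$. It \emph{follows} $h$ if $u^{-1}hv$ is moderate, and \emph{precedes} $h$ if $uhv^{-1}$ is moderate.

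A \emph{family} consists of a moderate $g$ and a non-empty set $\mathcal E$ of pairs of length $n$ following $g$. Its \emph{states} are the matrices $u^{-1}gv$. Let $\kappa$ be the supremum of $\limsup n^{-1}\log|\mathcal E|$ over all families. A family is \emph{extremal} if $|\mathcal E|\approx e^{\kappa n}$; a diagonal argument shows that one exists. By \eqref{rec} with $m=C$ and \eqref{start}, $\kappa\ge\kappa_0$.

Finally, $N(B,\delta)$ is the number of dyadic cubes of side about $\delta$ meeting $B$, matrices being points of $\RR^4$. For $s>0$ put
\[
\Lambda(s)=\inf\ \liminf\frac1n\log N(\text{states},e^{-sn}),
\]
with the infimum over extremal families. Since $\dim G=3$, we have $\Lambda(s)\le3s$.

\medskip
{\bf 2. Lemmas.} The first lemma uses the irrationality of $q$ to rule out coincidences between the two alphabets.

\begin{lemma}
There is $\nu_0$ with the following property. Suppose that $u,u'$ have equally many letters, that $v,v'$ have equally many letters, and that $\tr(u'u^{-1})=\tr(v'v^{-1})$. Then $u$ and $u'$ agree outside a block of at most $\nu_0$ consecutive letters.
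\end{lemma}

\begin{proof}
If a word $u$ has $\nu$ letters, with successive indices $k_1,\dots,k_{2\nu}$, then $d_u$ is the continuant of $\sqrt qk_1,\dots,\sqrt qk_{2\nu}$. Thus, as a polynomial in $q$,
\[
d_u=k_1\cdots k_{2\nu}\prod_{j=1}^\nu(q+z_j).
\]
Here $\pm\sqrt{z_j}$ are the eigenvalues of the symmetric tridiagonal matrix with zero diagonal and off-diagonal entries $(k_ik_{i+1})^{-1/2}$. So $0\le z_j\le4/M_1^2$ and $\sum z_j=\sum(k_ik_{i+1})^{-1}$. In particular $d_u$ and $|d_u^*|$ grow exponentially with $\nu$.

The function $|q^*+z|^2-(q+z)^2$ of the real variable $z$ is affine and not identically zero. For small $z>0$, therefore, $\log|q^*+z|-\log(q+z)$ has constant sign and modulus $\gg z$. Put $\Theta(u)=\log|d_u^*|-\log d_u$. On words in $\A_1$ it has constant sign, and $|\Theta(u)|\ge c\,\ell(u)$ with $c>0$ independent of $\A_2$. On words in $\A_2$ we have $\Theta(v)\ll_q\ell(v)/\log M_2$. We choose $M_2$ so that $|\Theta(v)|\le c\,\ell(v)/2$.

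Deleting common prefixes and suffixes does not change the traces. If $u\ne u'$, we may thus assume that their first letters differ and their last letters differ. Then $x_u-x_{u'}$, $y_u-y_{u'}$ and their conjugates have modulus $\asymp1$, and
\[
t:=\tr(u'u^{-1})=d_ud_{u'}(x_u-x_{u'})(y_u-y_{u'})+d_u/d_{u'}+d_{u'}/d_u .
\]
If many letters remain, $|t|\asymp d_ud_{u'}$ and $|t^*|\asymp|d_u^*d_{u'}^*|$. Since $|t|$ is then large, many letters remain in $v,v'$ too, and the same estimates hold for them. Hence
\[
2c\log|t|-O(1)\le\big|\log|t^*|-\log|t|\big|\le c\log|t|+O(1).
\]
This bounds $|t|$, and with it the number of remaining letters.
\end{proof}

\begin{lemma}
Let $h$ be moderate and $0\le t'\le t\le1$. For pairs of length $tn$:

a) following or preceding $h$ is unaffected by a change $\les e^{-tn}$ in $h$;

b) if $(u,v)$ follows $h$, so does its pair of prefixes of length $t'n$, and each of $u,v$ determines the other up to $e^{o(n)}$ possibilities;

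c) $\les e^{\kappa tn}$ pairs follow $h$, and $\les e^{\kappa tn}$ pairs precede $h$;

d) $\les e^{\kappa(t-t')n}$ pairs follow $h$ and have $x_v$ in a given interval of length $e^{-t'n}$.
\end{lemma}

\begin{proof}
Part \emph{a)} holds because $\|u\|\|v\|\approx e^{tn}$. By \eqref{norm}, $(u,v)$ follows $h$ exactly when $|[h;x_u,x_v]|\les e^{-tn}$. Passing to prefixes moves $x_u,x_v$ by $\les e^{-t'n}$. The condition also says that $\binom{x_v}1$ makes an angle $\les e^{-tn}$ with the line through $h^{-1}\binom{x_u}1$, and similarly with the roles exchanged. This proves \emph{b)}.

The first half of \emph{c)} is the definition of $\kappa$. It is uniform in $t$, as one sees by passing to a subsequence on which $t$ converges. The second half follows from $((uhv^{-1})^\dagger)^{-1}=(u^\dagger)^{-1}(h^\dagger)^{-1}v^\dagger$. In \emph{d)} there are $e^{o(n)}$ possible prefixes of length $t'n$, by \emph{b)}, and \emph{c)} bounds the continuations of each.
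\end{proof}

Take an extremal family and $0<\tau<1$, and cut each pair at length $(1-\tau)n$. Let $\Omega_\tau$ be the set of those prefixes having at least half the average number of continuations. By \emph{b)} and \emph{c)},
\begin{equation}\label{cut}
|\Omega_\tau|\approx e^{\kappa(1-\tau)n},\quad\text{and each member of $\Omega_\tau$ has $\approx e^{\kappa\tau n}$ continuations.}
\end{equation}
So $\Omega_\tau$ is an extremal family with parameter $(1-\tau)n$. The continuations of any one member form an extremal family with parameter $\tau n$.

\begin{lemma}
As $s$ decreases to $0$, $\Lambda(s)/s$ increases to a limit $\alpha$ with $0<\alpha\le3$.
\end{lemma}

\begin{proof}
The last remark gives $\Lambda(\tau s)\ge\tau\Lambda(s)$. It is therefore enough to show that $\Lambda(s)\ge\kappa$ for some $s$.

Suppose two pairs have states $h,h'$ within $O(e^{-sn})$. Since $u'u^{-1}$ is conjugate to $v'h'^{-1}hv^{-1}$,
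\[
|\tr(u'u^{-1})-\tr(v'v^{-1})|\les e^{(1-s)n}.
\]
The difference is an integer polynomial in $q$ of degree $O(n)$ and height $e^{O(n)}$. If $s$ is a large constant, it vanishes by Liouville's inequality. Split the family into $O(n^2)$ classes according to the numbers of letters. Within a class, Lemma 3.1 leaves $O(n)$ choices of $u'$ given $u$, and Lemma 3.2 leaves $e^{o(n)}$ choices of $v'$. So a cube of side $e^{-sn}$ contains the states of only $e^{o(n)}$ pairs.
\end{proof}

We now need Bourgain's projection theorem \cite{Bou}, in the form given by He \cite[Theorem 1]{He}. Given $0<\alpha<3$ and $\kappa_1>0$, there is $\epsilon_0>0$ such that the following holds for small $\delta$. Let $B$ lie in the unit ball of $\RR^3$, with $N(B,\delta)\ge\delta^{-\alpha+\epsilon_0}$, and take a probability measure on the lines through $0$. Assume that for every $\varrho\ge\delta$:
\begin{itemize}
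\item $N(B\cap B_0,\delta)\le\delta^{-\epsilon_0}\varrho^{\kappa_1}N(B,\delta)$ for all balls $B_0$ of radius $\varrho$;
\item the lines within angle $\varrho$ of any given plane have measure at most $\delta^{-\epsilon_0}\varrho^{\kappa_1}$.
\end{itemize}
Then, outside a set of lines of measure at most $\delta^{\epsilon_0}$, every $B'\subset B$ with $N(B',\delta)\ge\delta^{\epsilon_0}N(B,\delta)$ has an orthogonal projection meeting at least $\delta^{-\alpha/3-\epsilon_0}$ intervals of length $\delta$.

Identify $\RR^3$ with the polynomials $P$ of degree at most 2, and put $\pi^1_xP=P(x)$ and $\pi_x^2P=(P(x),P'(x))$.

\begin{lemma}
Let $\delta=e^{-\tau n}$ with $\tau>0$ fixed. Let $B\subset\RR^3$ have diameter $\les1$, with $\les1$ points in each ball of radius $\delta$. Let $(x_w)_{w\in W}$ be finitely many points of $[0,1]$, with $\les\varrho^\kappa|W|$ of them in each interval of length $\varrho\ge\delta$. Let $B_w\subset B$ satisfy $\sum_w|B_w|\ges|B||W|$.

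a) For fixed $\eta>0$ and $i\in\{1,2\}$, there are $\ges|W|$ indices $w$ with $N(\pi^i_{x_w}B_w,\delta)\ge\delta^\eta|B|^{i/3}$.

b) If $\alpha<3$, there is $\epsilon=\epsilon(\alpha,\kappa)>0$ with the following property. Suppose that $|B|\ge\delta^{-\alpha+\epsilon}$ and that each ball of radius $\varrho\ge\delta$ contains at most $\delta^{-\epsilon}\varrho^\alpha|B|$ points. Then there are $\ges|W|$ indices $w$ with $N(\pi^1_{x_w}B_w,\delta)\ge\delta^{-\alpha/3-\epsilon}$.
\end{lemma}

\begin{proof}
\emph{a)} It suffices to show that the failing indices carry less than half of $\sum|B_w|$. Otherwise, replace the other $B_w$ by the empty set; we must then produce a single successful index. H\"older's inequality gives
\[
\sum_{w_1,w_2,w_3}|B_{w_1}\cap B_{w_2}\cap B_{w_3}|\ges|B||W|^3 .
\]
For fixed small $\eta'>0$, the triples with two of the points $x_j=x_{w_j}$ within $\delta^{\eta'}$ contribute $\les\delta^{\kappa\eta'}|B||W|^3$. So some separated triple has an intersection $B'$ with $|B'|\ges|B|$. We claim that
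\[
|B'|^i\les\delta^{-O(\eta')}\prod_{j=1}^3N(\pi^i_{x_j}B',\delta).
\]
For $i=1$ this is Lagrange interpolation. For $i=2$ it is the Loomis--Whitney inequality in the basis $(X-x_j)^2$, whose members span the three kernels. Now take $\eta'$ small.

\emph{b)} The lines are spanned by $(1,x_w,x_w^2)$. A quadratic polynomial of norm 1 is $O(\varrho)$ on $[0,1]$ only within two intervals of length $O(\sqrt\varrho)$. After translating $B$ and rescaling it by $e^{o(n)}$, the projection theorem applies with $\kappa_1=\min(\alpha,\kappa/2)$, and we take $\epsilon=\epsilon_0/2$. There are $\ges|W|$ indices with $|B_w|\ges|B|$, and at most $\delta^{\epsilon_0}|W|$ of them are exceptional.
\end{proof}

\begin{lemma}
We have $\alpha=3$.
\end{lemma}

\begin{proof}
Suppose $\alpha<3$. Let $\eta$ be small in terms of the $\epsilon$ of Lemma 3.4, with $1/\eta\in\NN$. Let $\tau$ be small in terms of $\eta$, and put $\delta=e^{-\tau n}$. As $\Lambda(2\tau)\le2\tau\alpha$, there is an extremal family with
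\begin{equation}\label{up}
N':=N(\text{states},\delta^2)\le\delta^{-2\alpha-\eta}.
\end{equation}
Call cubes of side about $\delta^t$ cubes of level $t$, for $t\in\{0,\eta,2\eta,\dots,3\}$. By dyadic pigeonholing from level 3 upwards, shrink $\Omega_\tau$ by a factor $n^{O(1)}$ so that all occupied cubes of a given level contain comparable numbers of occupied cubes of level 3. Here a cube is occupied if it contains a state of $\Omega_\tau$. Let $N_t$ count the occupied cubes of level $t$. Since $\Omega_\tau$ is still extremal, Lemma 3.3 gives
\begin{equation}\label{low}
N_t\ges\delta^{-(\alpha-\eta)t}.
\end{equation}
Keep one prefix, with its state, in each occupied cube of level 3.

Fix an occupied cube $Q$ of level 1 and a state $h_Q$ in it. Let $W_Q$ be the set of all continuations $w=(u,v)$ of the prefixes kept in $Q$, and put $x_w=x_v$. These pairs follow $h_Q$, by Lemma 3.2\emph{a)}. Hence $|W_Q|\approx\delta^{-\kappa}$, and each prefix is continued by $\ges|W_Q|$ of them. By Lemma 3.2\emph{d)} the points $x_w$ satisfy the hypothesis of Lemma 3.4.

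To $h\in Q\cap G$ attach the polynomial $P_h(X)=[h_Q^{-1}h;X,X]$. Its coefficients give the traceless part of $h_Q^{-1}h$, which is a chart on $G$ near $1$. Hence $\|P_h-P_{\tilde h}\|\approx\|h-\tilde h\|$. For $w=(u,v)\in W_Q$ the matrix $u^{-1}h_Qv$ is moderate. Applying \eqref{norm} to $v^{-1}h_Q^{-1}(h-\tilde h)v$, we get
\begin{equation}\label{exp}
\|u^{-1}hv-u^{-1}\tilde hv\|\ges\delta^{-1}|(P_h-P_{\tilde h})(x_w)|+|(P_h-P_{\tilde h})'(x_w)| .
\end{equation}

Let $R\subset Q$ be occupied and of level 2. Call $(R,w)$ \emph{rich} if the values $P_h(x_w)$, for the kept $h\in R$ continued by $w$, meet $\gg H$ intervals of length $\delta^3$, where
\[
H=\delta^\eta(N_3/N_2)^{1/3}.
\]
Lemma 3.4\emph{a)} with $i=1$, applied to the polynomials $\delta^{-2}P_h$, shows that each $R$ is rich for $\ges|W_Q|$ indices.

Next take one polynomial $\delta^{-1}P_h$ from each $R\subset Q$, let $B_w$ consist of those with $(R,w)$ rich, and apply Lemma 3.4\emph{a)} with $i=2$. For $\ges|W_Q|$ indices $w$, the rich cubes give $\ges\delta^\eta(N_2/N_1)^{2/3}$ values of $\pi^2_{x_w}P_h$ at scale $\delta^2$. Within one $R$ this value varies by $\les\delta^2$. By \eqref{exp}, for each such $w$ the final states $u^{-1}hv$ meet $\ges\delta^\eta(N_2/N_1)^{2/3}H$ cubes $Q'$ of level 2.

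We have thus found $\ges N_1\delta^{-\kappa}\delta^\eta(N_2/N_1)^{2/3}H$ triples $(Q,w,Q')$. Given $Q'$, the pair $w$ precedes a fixed state in $Q'$, so it has $\les\delta^{-\kappa}$ possible values. Given $Q'$ and $w$, the state $h$ is known to within $\les\delta$, so $Q$ has $\les1$ possible values. Therefore
\begin{equation}\label{key}
N'\ges\delta^\eta N_1^{1/3}N_2^{2/3}H .
\end{equation}
With our $H$, the right side is $\delta^{2\eta}(N_1N_2N_3)^{1/3}$. So \eqref{up} and \eqref{low} force $N_2\les\delta^{-2\alpha-13\eta}$.

Together with \eqref{low} and the uniformity of the cubes, this bound shows that the set of polynomials $\delta^{-2}P_h$, $h\in R$, has at least $\delta^{-\alpha+O(\eta)}$ elements. It also shows that a ball of radius $\varrho\geq\delta$ contains a proportion at most $\delta^{-O(\eta)}\varrho^\alpha$ of them. The implied constants are absolute. Hence Lemma 3.4\emph{b)} applies, and we may repeat the proof of \eqref{key} with $H=\delta^{-\alpha/3-\epsilon}$. This gives $N'\ge\delta^{-2\alpha-\epsilon+O(\eta)}$, contradicting \eqref{up}.
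\end{proof}

\begin{lemma}
We have $\kappa=\kappa_0$. Moreover $I_n(g)\le e^{o(n)}$, uniformly on compact subsets of $G$.
\end{lemma}

\begin{proof}
Take an extremal family and $\eta>0$. Let $\tau$ be small and $\delta=e^{-\tau n}$. By Lemma 3.5 the states of $\Omega_\tau$ meet $\ges\delta^{-3+\eta}$ cubes of side $\delta$. By \eqref{cut} each state is followed by $\ges\delta^{-\kappa}$ pairs of length $\tau n$. There are $\les\delta^{-1-\kappa_0}$ such pairs in all.

If $(u,v)$ follows $h$, then $Z=T^{-x_u}hT^{x_v}$ is moderate, $|Z_{12}|\les\delta$ and $\det Z=1$. This confines $h$ to $\les\delta^{-2}$ cubes. Counting incidences gives $\kappa\le\kappa_0+\eta$. The second assertion now follows from \eqref{rec} with $m=C$.
\end{proof}

\begin{lemma}
There are $\vartheta>1$, $C_1\geq1$ and $c>0$ such that, for all large $n$ and all $g\in\K_0$,
\[
I_n(g)\le C_1I_{\vartheta n}(g)+e^{-cn}.
\]
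\end{lemma}

\begin{proof}
We first show that, for bounded $\mathcal B\subset\RR^4$ and $0\le m\le\tilde m$,
\begin{equation}\label{L2}
\int_{\mathcal B}|I_m(h)-I_{\tilde m}(h)|^2dh\ll e^{-\kappa_0m}.
\end{equation}
Let $h$ have entries $a,b,c,d$, and put $\psi(t)=\iint e(t(ay-dx-cxy))\,dm_1(x)\,dm_2(y)$. By Plancherel's theorem the integral over $b$ is $\ll\int\min(1,e^{-m}|t|)^2|\psi(t)|^2dt$. The integral of $|\psi(t)|^2$ over $(a,d)$ against $e^{-\pi(a^2+d^2)}$ is at most
\[
\iint e^{-\pi t^2|z-z'|^2}d(m_1\times m_2)(z)\,d(m_1\times m_2)(z')\ll|t|^{-1-\kappa_0},
\]
uniformly in $c$. This proves \eqref{L2}.

For large $m$, call $h\in\K$ \emph{bad} if
\[
I_{m-C}(h)>e^2I_{2m+C}(h)+e^{-\kappa_0m/4}.
\]
If $h$ is bad and $h'=\lambda h+O(e^{-3m})$ with $1\le\lambda\le2$, then
\[
I_{m-C-1}(h')-I_{2m+C+1}(h')\ge e^{-1}I_{m-C}(h)-eI_{2m+C}(h)\gg e^{-\kappa_0m/4}.
\]
These $h'$ fill a tube of volume $\gg e^{-9m}$. Taking at most one bad $h$ from each cube of side $e^{-3m}$, we get tubes of bounded overlap, because $\det h=1$. So by \eqref{L2} the bad elements meet $\ll e^{(9-\kappa_0/2)m}$ such cubes.

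By Lemma 3.5 we can fix $s>0$ with $\Lambda(3s)>(9-\kappa_0/2)s$. Put $m=sn$. There is $c'>0$ such that, for large $n$ and all $g\in\K_0$, at most $e^{(\kappa_0-c')n}$ pairs in $W_1(n)\times W_2(n)$ have $u^{-1}gv$ bad. Otherwise, since $\kappa=\kappa_0$, these pairs would form an extremal family along some sequence, and its states would meet too few cubes.

Now use the upper bound in \eqref{rec}. By Lemma 3.6 it has $\les e^{\kappa_0n}$ non-zero terms, each $\les1$. The bad terms total $\les e^{(\kappa_0-c')n}$. To the others we apply the definition of badness and then the lower bound in \eqref{rec}. We obtain
\[
I_{(1+s)n}(g)\le e^2C^2I_{(1+2s)n}(g)+e^{o(n)}\big(e^{-c'n}+e^{-\kappa_0sn/4}\big).
\]
This is the assertion, with $\vartheta=(1+2s)/(1+s)$.
\end{proof}

{\bf 3. Proof of Theorem 2.} Fix $n_0$ so large that \eqref{start} and Lemma 3.7 hold for $n\ge n_0$, and that $\sum_{j\ge0}C_1^je^{-cn_j}\le c_1/2$, where $n_j=\vartheta^jn_0$. Let $m'\ge e^{2n_0}$ and $\lambda=m/m'$. By \eqref{start} there is $b(x)=(mx+l)/m'$ such that $g=A^{-1}b\in\K_0$ has $I_{n_0}(g)\ge c_1$. Iterating Lemma 3.7,
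\[
I_{n_j}(g)\ge\tfrac12c_1C_1^{-j}\ge n_j^{-O(1)}.
\]
Choose $t_0\geq0$ so large that $h\in\K$, $x,y\in[0,r]$ and $|[h;x,y]|\le e^{-t_0}$ imply $|h(y)|\le1/2$. Put $n=n_j-t_0-C$. By \eqref{rec}, at least $e^{\kappa_0n}n^{-O(1)}$ pairs in $W_1(n)\times W_2(n)$ have $I_{t_0}(u^{-1}gv)\ne0$.

By pigeonholing and Lemma 3.2\emph{b)}, for large $j$ we can select at least $e^{\kappa_0n/2}$ of these pairs so that the words $u$ are distinct and have equally many letters, and likewise the words $v$. Let $S$ consist of their states $(Au)^{-1}bv\in\K$. Then \emph{i)} and \emph{ii)} hold.

To prove \emph{iii)}, let $h_i=u_i^{-1}gv_i$, with consecutive pairs distinct. The product in \emph{iii)} is conjugate to
\begin{equation}\label{word}
(g^{-1}u_1u_2^{-1}g)(v_2v_3^{-1})(g^{-1}u_3u_4^{-1}g)\cdots(g^{-1}u_{2\nu-1}u_{2\nu}^{-1}g)(v_{2\nu}v_1^{-1}),
\end{equation}
where only the last factor can be trivial. After cancellation, each non-trivial $u_iu_k^{-1}$ or $v_iv_k^{-1}$ has the form $\iota T^{e_1}\iota\cdots T^{e_t}\iota$, with $t\ge1$ and all exponents of modulus at least $M_1$. Its image under $*$ therefore maps $D^c$ into $D$.

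Since $b^*=b$, \eqref{disj} shows that $D$ and $D'=(g^*)^{-1}D$ are disjoint closed discs on the sphere. So the image of \eqref{word} under $*$ sends a point outside $D\cup D'$ into $D'$, and is not the identity map. This proves \emph{iii)}. The case $\nu=1$ shows that the selected states are distinct, so we may take $c_0=\kappa_0/2$. \qed

\section{Proof of Theorem 3}

In this section we work in $\bar G={\rm PSL}_2(\RR)$, and write $H^{(\delta)}$ for the $\delta$-neighbourhood of $H$. We use \cite[Theorem 6.7]{BIS} in the following form.

\begin{lemma}
Let $B\subset\bar G$ be bounded and measurable, and let $d_1,d_2>0$. There are $c,\epsilon_1>0$ with the following property. Let $\epsilon<\epsilon_1$, and let $\mu$ be a finitely supported symmetric probability measure on the $\epsilon$-neighbourhood of $1$. Suppose that, for all small $\delta$ and all proper closed connected subgroups $H$,
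\begin{equation}\label{esc}
\mu^{*2k}(H^{(\delta)})<\delta^{d_1},\qquad k=\Big\lfloor d_2\frac{\log(1/\delta)}{\log(1/\epsilon)}\Big\rfloor .
\end{equation}
Then $\|\mu*W\|_2\le\epsilon^c\|W\|_2$ for all $W\in L^2(B)$ orthogonal to some finite-dimensional subspace.
\end{lemma}

Suppose that $F$ is regular and that $q=q_F$ is algebraic and irrational. We have
\begin{equation}\label{rho}
\rho(p)\ne0\quad\text{if $p$ is large and }|a(p)|\ge p^{-1/2},
\end{equation}
since the first sum in the definition of $\rho(p)$ is $a(p)+O(1/p)$. By \eqref{div} the reciprocals of these primes have a divergent sum. Fix two of them, $p,p'\ge C_0$, in one dyadic interval, and put $\rho_0=\overline{\rho(p)}\rho(p')\ne0$. Take $b$ and $S$ from Theorem 2 with $m=p$, $m'=p'$. All constants below are independent of $n$.

By Theorem 1\emph{i)} and periodicity, $U_j\circ u-U_j\to0$ in $L^2_{\rm loc}(-1,\infty)$ for every $u\in\W$. If $h=u^{-1}bv$, we may thus replace $U_j(hx)$ by $U_j(bvx)$ and $U_j(x)$ by $U_j(vx)$. Theorem 1\emph{ii)} gives
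\begin{equation}\label{corr}
U_j(hx)\overline{U_j(x)}\,dx\to\rho_0\,dx\quad\text{on }\{x:|x|<1,\ |hx|<1\},\qquad h\in S .
\end{equation}

Some ball of radius $e^{-c_0n/6}$ contains $N\gg e^{c_0n/2}$ elements $h_1,\dots,h_N$ of $S$. Let $\mu$ be the distribution of $h_i^{-1}h_{i'}$ for independent uniform $i,i'$. For large $n$ it is supported within $\epsilon=e^{-c_0n/7}$ of $1$.

\begin{lemma}
There are $d_1,d_2>0$ such that \eqref{esc} holds for all large $n$.
\end{lemma}

\begin{proof}
By Theorem 2\emph{iii)}, the elements $t_i=h_1^{-1}h_i$, $i\ge2$, freely generate a free group. In its regular representation a sum of $N-1$ free generators has norm at most $2\sqrt N$. So $\mu$ has norm at most $9/N$, and every atom of $\mu^{*2k}$ has mass at most $(9/N)^{2k}$.

Let $\Sigma$ be the part of the support of $\mu^{*2k}$ in $H^{(\delta)}$. Its elements have norm $(1+\epsilon)^{O(k)}$. Every proper connected subgroup of $\bar G$ is metabelian. So, if $d_2$ is small, each $z=[[z_1,z_2],[z_3,z_4]]$ with $z_i\in\Sigma$ lies within $\delta^{1/2}$ of $1$.

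By Theorem 2\emph{i)}, the entries of $(pp')^{32k}z$ are integer polynomials in $q$ of degree $O(nk)$ and height $e^{O(nk)}$. By Liouville's inequality, $z\ne1$ would put $z$ at distance at least $e^{-O(nk)}=\delta^{O(d_2)}$ from $1$. Hence $z=1$ if $d_2$ is small enough.

In a free group the centralizer of a non-trivial element is cyclic, and has $O(L)$ elements of length at most $L$. The elements of $\Sigma$ have length at most $4k$. If they all commute, $|\Sigma|\ll k$. If $[z_3,z_4]\ne1$, then for $z_1\in\Sigma$ the commutator $[z_3,z_1]$ has $O(k)$ possible values, each arising from $O(k)$ elements $z_1$. In both cases
\[
\mu^{*2k}(H^{(\delta)})\ll k^2(9/N)^{2k}\le k^2\epsilon^{2k},
\]
and we may take $d_1=d_2$.
\end{proof}

Choose $x_0$ with $|x_0|,|h_1x_0|\le1/2$. Let $B$ be a compact neighbourhood of $1$ so small that $Bx_0$ and $h_1B^2x_0$ lie in $[-3/4,3/4]$. Since $h_1\in\K$, it can be taken independent of $n$. Fix a continuous $\varphi\ge0$ supported in $B$ with integral $1$, and put
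\[
W_j(g)=\varphi(g)U_j(gx_0),\qquad W_j'(g)=1_{h_1B^2}(g)U_j(gx_0).
\]
The map $g\mapsto gx_0$ is a submersion. So these functions have $L^2$-norm $O(1)$, and $W_j\to0$ weakly. For large $n$ we have $h_iB\subset h_1B^2$, and \eqref{corr} gives
\[
\int_{\bar G}W_j(h_i^{-1}g)\overline{W_j'(g)}\,dg\to\overline{\rho_0}\qquad(j\to\infty)
\]
for every $i$. Averaging over $i$, we obtain
\[
\liminf_{j\to\infty}\,\langle\mu*W_j,W_j\rangle=\liminf_{j\to\infty}\Big\|\frac1N\sum_iW_j(h_i^{-1}\,\cdot\,)\Big\|_2^2\gg|\rho_0|^2 .
\]
On the other hand, the projection of $W_j$ on any finite-dimensional space tends to $0$. By Lemmas 4.1 and 4.2 the left side is therefore $\ll\epsilon^c$. For large $n$ this is a contradiction. \qed

\section{Proof of Theorem 4 and Corollary}

Let $q=r/s$ in lowest terms, and suppose that a prime $p$ divides $s$. By \eqref{nolac}, the classes modulo $r$ which contain infinitely many primes as in \eqref{rho} generate $(\ZZ/r\ZZ)^\times$. So there is a squarefree $m$ with $m\equiv p\pmod r$, $p\nmid m$ and $\rho(m)\ne0$. Put $\xi=1/(qp)$. Then $l=(p-m)\xi$ is an integer.

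The maps $\gamma_k(x)=x/(qkx+1)$ satisfy
\[
\gamma_p(x)=\xi-\frac{\xi^2}{x+\xi},\qquad\gamma_1(x)=p\xi-\frac{p^2\xi^2}{x+p\xi},
\]
and consequently
\[
m\gamma_p(x)+l=\gamma_1\Big(\frac{p^2x+pl}m\Big).
\]
By Theorem 1\emph{i)}, on an interval of large positive $x$ the products
\[
U_j(m\gamma_p(x)+l)\overline{U_j(\gamma_p(x))}\quad\text{and}\quad U_j\Big(\frac{p^2x+pl}m\Big)\overline{U_j(x)}
\]
have the same weak limit. By Theorem 1\emph{ii)}, $\overline{\rho(m)}=\overline{\rho(p^2)}\rho(m)$, whence $|\rho(p^2)|=1$. But $\rho(p^2)$ is the normalized inner product of the vector $(a(p^i)p^{-i/2})_i\in\ell^2(\ZZ)$ with its shift by two places. Its modulus is less than $1$, because this shift has no eigenvector. Hence $s=1$, which proves Theorem 4.

Finally, \eqref{nolac} implies \eqref{div}. A function as in the Corollary is therefore regular, and Theorems 3 and 4 apply to it. \qed

\end{document}
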